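\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=1.25in,right=1.25in,top=1in,bottom=1in]{geometry}
\usepackage{mathpazo}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Alt}{\mathsf{Alt}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vc}{\operatorname{Vec}}
\newcommand{\ip}[2]{\left\langle #1,\,#2\right\rangle}

\title{Weak Decoupling, Tensor Cubes, and a Superlinear\\
Lower Bound for the Real Hurwitz Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
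\maketitle

\begin{abstract}
Hurwitz asked in 1898 how many squares of bilinear forms are needed to write
$(x_1^2+\dots+x_n^2)(y_1^2+\dots+y_n^2)$. Over the reals, $O(n^2/\log n)$ squares suffice,
while topological arguments show that $(2-o(1))n$ are necessary. It has been open whether
$O(n)$ squares suffice.

\smallskip
We show that they do not: every real identity has at least $n^{5/4}/8$ squares. With $r$
variables in the first factor and $s$ in the second, the bound is $(rs)^{5/8}/8$. This also
improves the $\Omega(n^{6/5})$ bound of Hrube\v{s}, Wigderson and Yehudayoff, which applies
only to identities with integer coefficients. For the form $\|x\|^2\|y\|^2-\langle x,y\rangle^2$
of Lagrange's identity we obtain the larger bound $(1-o(1))n^{3/2}$.

\smallskip
The proof uses powers, as Bhattiprolu, Ghosh, Guruswami, Lee and Tulsiani do in polynomial
optimization. We take a tensor power of a matrix representation of the form, decouple its
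indices into just two blocks, and compare different reshapings of the result. This bounds the
Frobenius norm of every positive semidefinite representation, and hence bounds its rank from below.
\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{sum-of-squares formula of size} $[r,s,N]$ is a polynomial identity
\begin{equation}\label{eq:formula}
(x_1^2+\dots+x_r^2)\,(y_1^2+\dots+y_s^2)~=~z_1^2+\dots+z_N^2
\end{equation}
in which each $z_a$ is a bilinear form in $x$ and $y$. Write $S_{\R}(n)$ for the least $N$ such
that a formula of size $[n,n,N]$ exists with real coefficients. Equivalently, $S_{\R}(n)$ is the
least $N$ for which there is a bilinear map $z:\R^n\times\R^n\to\R^N$ with
$\|z(x,y)\|=\|x\|\,\|y\|$. Define $S_{\mathbb{Z}}(n)$ and $S_{\mathbb{C}}(n)$ in the same way
from \eqref{eq:formula}.

Multiplication of real numbers, complex numbers, quaternions and octonions gives $S_{\R}(n)=n$
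for $n=1,2,4,8$. Hurwitz \cite{Hur98} proved that there are no other such $n$, and asked which
sizes are possible in general. The question has since been linked to vector fields on spheres,
immersions of projective spaces and polynomial maps between spheres; see Shapiro's book
\cite{Sha00}. Hrube\v{s}, Wigderson and Yehudayoff \cite{HWY11} drew attention to its asymptotic
form, by relating the complex version to non-commutative circuit complexity.

Little is known about the growth of $S_{\R}(n)$. The formulas of Radon \cite{Rad22} and Hurwitz
\cite{Hur23} give $S_{\R}(n)=O(n^2/\log n)$. To our knowledge, the best previous lower bound is
$(2-o(1))n$ (see \cite{HWY11,Sha00}). It uses only that $z(x,y)\neq0$ for nonzero $x$ and $y$.
Multiplication of polynomials has this property with $N=2n-1$, so no argument of that kind can
give a superlinear bound.

In this paper we prove that $S_{\R}(n)$ is superlinear by a polynomial factor. The proof uses
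only linear algebra.

\subsection{Our Results}

\begin{theorem}\label{thm:main}
Every real sum-of-squares formula of size $[r,s,N]$ satisfies
\[
N~\ge~\tfrac18\,(rs)^{5/8}.
\]
In particular, $S_{\mathbb{Z}}(n)\ge S_{\R}(n)\ge n^{5/4}/8$ for every $n$.
\end{theorem}

\begin{remark}
The same bound holds over every formally real field. A formula over such a field is a formula
over its real closure, and Tarski's transfer principle then gives a real formula of the same size.
\end{remark}

\begin{remark}
The proof depends on positivity. It gives no bound on $S_{\mathbb{C}}(n)$, and so it does not
yield the circuit lower bounds of \cite{HWY11}.
\end{remark}

Lagrange's identity writes $\|x\|^2\|y\|^2-\langle x,y\rangle^2$ as a sum of $\binom n2$ squares.
The cross products in dimensions $3$ and $7$ do so with $n$ squares. This form has an additional
symmetry, which leads to a shorter proof and a larger exponent.

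\begin{theorem}\label{thm:lagrange}
If $\|x\|^2\|y\|^2-\langle x,y\rangle^2$ is a sum of $N$ squares of real bilinear forms on
$\R^n\times\R^n$, then $N\ge(1-o(1))\,n^{3/2}$.
\end{theorem}

\subsection{Connection to Matrix Representations and Weak Decoupling}

Let $f(x,y)=\|x\|^2\|y\|^2$ for $x\in\R^r$ and $y\in\R^s$. A symmetric matrix $M$ is a
\emph{matrix representation} of $f$ if $(x\otimes y)^TM(x\otimes y)=f(x,y)$ for all $x,y$.
A formula of size $[r,s,N]$ gives a positive semidefinite (PSD) representation of rank at most $N$.
Every representation has trace $rs$, so a representation of small rank has large Frobenius norm.
Theorem~\ref{thm:main} is therefore a consequence of the following statement.

\begin{theorem}\label{thm:frob}
Every PSD matrix representation $\Gamma$ of $f$ satisfies $\|\Gamma\|_F^2\le 8\,(rs)^{11/8}$.
\end{theorem}

Our use of powers follows the work of Bhattiprolu, Ghosh, Guruswami, Lee and Tulsiani \cite{BGGLT17} on
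optimization over the sphere. They replace a form by one of its powers, because the indices of a
representation of the power can be rearranged in many more ways. Their \emph{weak decoupling}
lemmas split the variables into two blocks, whereas classical decoupling uses one block per index.
Their ``Tetris theorem'' controls a rearranged tensor power of a matrix through the reshapings of
that matrix.

We work with the cube $\Gamma^{\otimes3}$, which has six row indices. Full decoupling
tests the cube on a product of six unit vectors. The result is always $1$, which says nothing about
$\Gamma$. With no decoupling, we only learn that the cube has norm $\|\Gamma\|^3$. With two blocks,
there is still an exact cancellation, and the test vectors are rich enough to detect low rank.
No theorem of \cite{BGGLT17} is used as a black box. Our decoupling lemma has a different
statement from theirs, and we prove it directly.

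\subsection{Related Previous and Recent Works}

\noindent\textbf{Real Coefficients.}
The case $N=s$ is settled by the Hurwitz--Radon theorem \cite{Rad22,Hur23}. Topological lower
bounds go back to Hopf \cite{Hop41} and Stiefel. They were strengthened through non-immersion
theorems for projective spaces \cite{Jam63}, and through the nonsingular maps hidden in a formula
\cite{Lam85}. These methods determine many small cases, but the bounds they have given for
$S_{\R}(n)$ are linear in $n$.

\medskip\noindent\textbf{Integer Coefficients.}
An integer formula is a combinatorial object, namely a consistently signed intercalate matrix
\cite{Sha00}. Hrube\v{s}, Wigderson and Yehudayoff \cite{HWY13} used this structure to prove
$S_{\mathbb{Z}}(n)=\Omega(n^{6/5})$. Theirs is the closest earlier result. Theorem~\ref{thm:main}
removes the integrality assumption and raises the exponent.

\medskip\noindent\textbf{Complex Coefficients.}
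A bound $S_{\mathbb{C}}(n)=\Omega(n^{1+\varepsilon})$ would imply an exponential lower bound for
non-commutative circuits computing the permanent \cite{HWY11}. In the other direction, Hrube\v{s}
\cite{Hru24} constructed complex formulas with $O(n^{1.62})$ squares. His construction does not
give real formulas.

\medskip\noindent\textbf{Gram Matrices and Partial Transposes.}
Describing sums of squares by PSD matrices is the Gram matrix method \cite{CLR95}. The convex set
of PSD representations of $f$ has been studied as a moduli space of orthogonal multiplications
\cite{Par83,Tot87}. Several of our tools are familiar in quantum information theory. These include
the partial transpose \cite{Per96}, and the fact that real product vectors cannot detect a
Kronecker product of two antisymmetric matrices \cite{CFR01}. Tensor powers are tested on vectors
entangled across copies in \cite{WH02,HW08}, and such tests are bounded using partial transposes in
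\cite{CSW12,Mon13}.

\subsection{Organization of the Paper}

Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:overview} explains the argument in a
model case. Section~\ref{sec:decouple} proves the decoupling lemma and introduces an extremal
quantity $B^*$. Section~\ref{sec:upper} bounds $B^*$ from above. Section~\ref{sec:lower} bounds it
from below and deduces Theorems~\ref{thm:frob} and~\ref{thm:main}. Theorem~\ref{thm:lagrange} is
proved in Section~\ref{sec:lagrange}.

\section{Preliminaries and Notation}\label{sec:prelim}

All vectors and matrices are real. We fix $r,s\ge1$ and put $D:=rs$. For a matrix, $\|\cdot\|$ is
the spectral norm, $\|\cdot\|_F$ is the Frobenius norm, and $\ip{M}{M'}=\Tr(M^TM')$. The space of
antisymmetric $r\times r$ matrices is denoted $\Alt_r$.

\medskip\noindent\textbf{Matrices and Tensors.}
The entries of a matrix $M$ on $\R^r\otimes\R^s$ are written $M[ij,kl]$, with $i,k\in[r]$ and
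$j,l\in[s]$. We call a tensor factor $\R^r$ an \emph{$x$-leg} and a tensor factor $\R^s$ a
\emph{$y$-leg}. For any matrix $M$, let $\vc(M)$ be the vector of its entries. Thus an $r\times s$
matrix gives a vector with two legs. A matrix on $\R^r\otimes\R^s$ gives a vector with four legs,
two from its rows and two from its columns.

The \emph{partial transpose} $M^\tau$ is the reshaping that exchanges the two $y$-legs:
\[
M^\tau[ij,kl]~:=~M[il,kj].
\]
It preserves symmetry and the Frobenius norm, and $\ip{M^\tau}{M'}=\ip{M}{M'^{\,\tau}}$.

\medskip\noindent\textbf{Representations.}
Comparing coefficients shows that a symmetric matrix $M$ represents $f$ if and only if
$M+M^\tau=2I$. So the set of PSD representations is
\[
\cG~:=~\{\,G\succeq0~:~G^\tau=2I-G\,\}.
\]
A \emph{factorization} of a PSD matrix $G$ on $\R^r\otimes\R^s$ is a finite list of $r\times s$
matrices $A_a$ with $G=\sum_a\vc(A_a)\vc(A_a)^T$. If \eqref{eq:formula} holds with
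$z_a=x^TA_ay$, then $A_1,\dots,A_N$ is a factorization of a member of $\cG$.

\begin{lemma}\label{lem:basic}
A PSD matrix $G$ lies in $\cG$ if and only if $G-I\in\Alt_r\otimes\Alt_s$. The set $\cG$ is convex
and compact, and contains $I$. Moreover, every $G\in\cG$ has the following properties.
\begin{enumerate}
\item[(a)] $\sum_jG[ij,kj]=s\,\delta_{ik}$ and $\sum_iG[ij,il]=r\,\delta_{jl}$. In particular,
$\Tr G=D$.
\item[(b)] Every factorization of $G$ satisfies $\sum_aA_aA_a^T=sI$ and $\sum_aA_a^TA_a=rI$.
\item[(c)] $\|G\|\le\sqrt D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X=G-I$. The condition $G^\tau=2I-G$ says that $X[ij,kl]$ changes sign when $j$ and $l$ are
exchanged. Since $X$ is symmetric, it then also changes sign when $i$ and $k$ are exchanged. This
is the first claim. Antisymmetric matrices have trace zero, which gives (a), and (b) restates (a).
The set $\cG$ is closed and convex, and it is bounded because its members are PSD with trace $D$.

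For (c), write a vector $\xi\in\R^r\otimes\R^s$ as $\sum_m\sigma_m\,x_m\otimes y_m$ by the singular
value decomposition. There are at most $\min(r,s)$ terms, and $\|G^{1/2}(x_m\otimes y_m)\|=1$ for
each of them. Hence $\|G^{1/2}\xi\|\le\sum_m\sigma_m\le\sqrt{\min(r,s)}\,\|\xi\|$, and so
$\|G\|\le\min(r,s)\le\sqrt D$.
\end{proof}

\section{Overview of Proofs and Techniques}\label{sec:overview}

This section is informal, and nothing later depends on it. Suppose that $\Gamma\in\cG$ has rank $N$,
and that all its nonzero eigenvalues equal $\lambda=D/N$, which we take to be large. Our aim is to
show that $\lambda=O(D^{3/8})$. The full proof makes no assumption about the spectrum.

\subsection{Warmup: $\Omega(n^{6/5})$ for a Flat Spectrum}

Each of the three copies in $\Gamma^{\otimes3}$ acts on two legs. Divide the six legs into two
blocks, so that each block has one leg of each copy. Let $\psi=u\otimes v$ be a product of two
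tensors, one for each block. We allow $u$ and $v$ to have extra legs, on which $\Gamma^{\otimes3}$
acts as the identity.

Write $\Gamma=I+X$ and expand $\ip{\psi}{\Gamma^{\otimes3}\psi}$. The terms with an odd number of
factors $X$ vanish by antisymmetry. In particular the term $X^{\otimes3}$ vanishes, although it is
the only one whose norm has order $\lambda^3$. Apart from $\|\psi\|^2$, what remains involves only
two copies at a time. One copy of $\Gamma$ contributes exactly $\|\psi\|^2$, and a second multiplies
this by at most $\lambda$. Therefore
\begin{equation}\label{eq:warm}
\ip{\psi}{\Gamma^{\otimes3}\psi}~\le~3\lambda\,\|\psi\|^2 .
\end{equation}

Now take both $u$ and $v$ to be $\vc(\Gamma)$, so that $\|\psi\|^2=(\lambda D)^2$. The left side of
\eqref{eq:warm} is the squared length of a vector $w$. We estimate this length by pairing $w$ with
the list of all products $A_aA_b^TA_c$ from a factorization of $\Gamma$. The pairing is a contraction
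of five copies of $\Gamma$. The relation $\Gamma^\tau=2I-\Gamma$ turns it into ordinary matrix
products, and gives $\|w\|^2=\Omega(\lambda^8)$. Comparing with \eqref{eq:warm}, we get
$\lambda^5=O(D^2)$. For $r=s=n$ this is $N=\Omega(n^{6/5})$.

\subsection{Improving the Exponent via an Extremal Triple}

To do better, we show that the two-copy terms above are $O(D^3)$ for every $\Gamma\in\cG$. This gives
$\lambda^8=O(D^3)$, as desired.

The two-copy terms are controlled by $\Tr T^2$, where $T$ is a PSD matrix built from three members
of $\cG$ and $\Tr T=D^2$. After a reshaping, $\Tr T^3$ is bounded by a value of a cube on a two-block
product vector. The same cancellation then reduces $\Tr T^3$ to new two-copy terms, multiplied by
$O(D)$.

The new terms involve other members of $\cG$. For this reason we choose the triple that maximizes
$\Tr T^2$, and call the maximum $B^*$. For that triple $\Tr T^3=O(DB^*)$, and the inequality
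$(\Tr T^2)^2\le\Tr T\cdot\Tr T^3$ gives $B^*=O(D^3)$.

\section{Weak Decoupling for the Cube}\label{sec:decouple}

\subsection{Reduction from Three Copies to Two}

Consider a space $(\R^r\otimes\R^s)^{\otimes3}\otimes\cK\otimes\cK'$, where $\cK$ and $\cK'$ are
finite-dimensional auxiliary spaces. For a matrix $M$ on $\R^r\otimes\R^s$, let $M^{(p)}$ act as $M$
on the $p$-th copy and as the identity elsewhere. We abbreviate $M^{(1)}M^{(2)}M^{(3)}$ to
$M^{\otimes3}$.

\begin{definition}[Split Vector]
Assign one leg of each copy, together with $\cK$, to a first block. Assign the other three legs,
together with $\cK'$, to a second block. A vector is \emph{split} if, for some such assignment, it
equals $u\otimes v$ with $u$ on the first block and $v$ on the second.
\end{definition}

A block may receive the $x$-leg of one copy and the $y$-leg of another.

\begin{lemma}[Weak Decoupling]\label{lem:decouple}
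Let $K=I+X\in\cG$, and let $\psi$ be split. Then
\[
\ip{\psi}{K^{\otimes3}\psi}~=~\|\psi\|^2+\sum_{1\le p<q\le3}\ip{\psi}{X^{(p)}X^{(q)}\psi}.
\]
\end{lemma}

\begin{proof}
We have $K^{\otimes3}=\sum_{\mathcal{S}\subseteq\{1,2,3\}}\prod_{p\in\mathcal{S}}X^{(p)}$. By
Lemma~\ref{lem:basic}, $X$ is a sum of Kronecker products of two antisymmetric matrices. So the term
indexed by $\mathcal{S}$ is a sum of matrices $Z\otimes Z'$, where $Z$ acts on the first block and is
a Kronecker product of $|\mathcal{S}|$ antisymmetric matrices and an identity matrix. If
$|\mathcal{S}|$ is odd, then $Z$ is antisymmetric, and
$\ip{\psi}{(Z\otimes Z')\psi}=\ip{u}{Zu}\ip{v}{Z'v}=0$.
\end{proof}

\subsection{Bounding the Two-Copy Terms}

Number the legs of $\R^r\otimes\R^s\otimes\R^r\otimes\R^s$ by $1,2,3,4$. For a matrix $M$ on
$\R^r\otimes\R^s$, write $M_{12}$, $M_{34}$, $M_{32}$ or $M_{14}$ for $M$ acting on the indicated
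$x$-leg and $y$-leg.

\begin{definition}
For $G,K,H\in\cG$, let $\Lambda=G_{12}H_{34}$ and define
\[
B(G,K,H)~:=~\Tr\left(\Lambda K_{32}\Lambda K_{32}\right),
\qquad
B^*~:=~\max_{G,K,H\in\cG}B(G,K,H).
\]
\end{definition}

The maximum exists by compactness. Write $K=I+X$ and $X=\sum_\nu P_\nu\otimes Q_\nu$, with $P_\nu$ and
$Q_\nu$ antisymmetric. Since $G^2$ is symmetric,
\[
\Tr(\Lambda^2X_{32})=\sum_\nu\Tr\big(G^2(I\otimes Q_\nu)\big)\Tr\big(H^2(P_\nu\otimes I)\big)=0 .
\]
It follows that
\begin{equation}\label{eq:B}
B(G,I+X,H)~=~\|G\|_F^2\,\|H\|_F^2+\big\|\Lambda^{1/2}X_{32}\Lambda^{1/2}\big\|_F^2 .
\end{equation}
So $B^*>0$, and each of the two terms on the right is at most $B^*$. Exchanging legs $1,2$ with legs
$3,4$ shows that $\|\Lambda^{1/2}X_{14}\Lambda^{1/2}\|_F^2\le B(H,I+X,G)\le B^*$ as well.

\begin{definition}[Two-Link Term]
Let $G,H\in\cG$, and let $\phi=\vc(G)\otimes\vc(H)$, a vector with eight legs. A \emph{link} is a
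pair consisting of an $x$-leg and a $y$-leg, one belonging to $\vc(G)$ and the other to $\vc(H)$.
A \emph{two-link term} is a number $\ip{\phi}{XX'\phi}$, where $I+X,\,I+X'\in\cG$ and the matrices
$X$ and $X'$ act on two disjoint links.
\end{definition}

\begin{lemma}\label{lem:link}
Every two-link term has absolute value at most $81B^*$.
\end{lemma}

\begin{proof}
We first rewrite the term as a trace. For a matrix $Z$ acting on a single leg, let $\overline Z$ be
$Z\otimes I$ if that leg is an $x$-leg, and $I\otimes Z$ if it is a $y$-leg. Let $Z$ and $Z'$ be
antisymmetric matrices acting on two different legs of $\vc(G)$. If one is a row leg and the other a
column leg, then
\[
\ip{\vc(G)}{ZZ'\vc(G)}~=~-\Tr\big(G\,\overline Z\,G\,\overline{Z'}\big).
\]
Otherwise the two legs are an $x$-leg and a $y$-leg on the same side. Exchanging the two $y$-legs
puts them on opposite sides and replaces $G$ by $G^\tau$. So the same formula holds with $G^\tau$ in
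place of $G$ on the right. The same applies to $H$.

Expand $X$ and $X'$ as sums of Kronecker products of antisymmetric matrices, and apply these formulas
to $\vc(G)$ and to $\vc(H)$. The two minus signs cancel, and we obtain
\[
\ip{\phi}{XX'\phi}~=~\Tr\left(\Xi\,Y\,\Xi\,Y'\right),
\qquad \Xi=\widetilde G_{12}\widetilde H_{34}.
\]
Here $\widetilde G\in\{G,G^\tau\}$, $\widetilde H\in\{H,H^\tau\}$, $Y\in\{X_{32},X_{14}\}$ and
$Y'\in\{X'_{32},X'_{14}\}$, and the choices depend only on the two links.

Next we compare $\Xi$ with a PSD matrix. Put $\widehat G=(2I+G)/3$ and $\widehat H=(2I+H)/3$. Both lie
in $\cG$ by convexity. Since $G^\tau=2I-G$, we have
$-3\widehat G\preceq\widetilde G\preceq3\widehat G$, and likewise for $H$. As $\widehat G$ and
$\widehat H$ are positive definite, this gives
\[
\Xi~=~9\,L^{1/2}CL^{1/2},
\qquad\text{where } L=\widehat G_{12}\widehat H_{34}\text{ and }\|C\|\le1 .
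\]
By the Cauchy--Schwarz inequality,
\begin{align*}
\left|\Tr(\Xi Y\Xi Y')\right|
&=81\left|\Tr\big(C\cdot L^{1/2}YL^{1/2}\cdot C\cdot L^{1/2}Y'L^{1/2}\big)\right|\\
&\le81\,\big\|L^{1/2}YL^{1/2}\big\|_F\,\big\|L^{1/2}Y'L^{1/2}\big\|_F .
\end{align*}
Each Frobenius norm is at most $\sqrt{B^*}$, by \eqref{eq:B} and the remarks after it, applied to
$\widehat G$ and $\widehat H$.
\end{proof}

\section{Upper Bounding $B^*$}\label{sec:upper}

\begin{theorem}\label{thm:upper}
$B^*\le 9\cdot244\,D^3$.
\end{theorem}

Throughout this section, $G,K,H\in\cG$ is a triple attaining $B^*$. We write $K=I+X$ and
$\Lambda=G_{12}H_{34}$, and define the PSD matrix
\[
T~:=~\Lambda^{1/2}K_{32}\Lambda^{1/2}.
\]
Then $\Tr T^2=B^*$. Tracing out legs $1$ and $4$ with Lemma~\ref{lem:basic}(a) gives
$\Tr T=rs\Tr K=D^2$. It remains to bound $\Tr T^3$.

\subsection{Relating $\Tr T^3$ to a Split Vector}

Concatenate a factorization of $2I$ with a factorization of $G$ to get a list $(E_\alpha)$. Let
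$\varepsilon_\alpha=1$ on the first part of the list and $\varepsilon_\alpha=-1$ on the second.
Define $(F_\beta)$ and $\eta_\beta$ from $H$ in the same way. Then
\begin{equation}\label{eq:signed}
G^\tau=\sum_\alpha\varepsilon_\alpha\vc(E_\alpha)\vc(E_\alpha)^T,
\qquad
H^\tau=\sum_\beta\eta_\beta\vc(F_\beta)\vc(F_\beta)^T .
\end{equation}
Lemma~\ref{lem:basic}(b), applied to $I$, $G$ and $H$, gives
\begin{equation}\label{eq:marg}
\sum_\alpha E_\alpha E_\alpha^T=3sI,\qquad\sum_\beta F_\beta^TF_\beta=3rI .
\end{equation}
Define two tensors by
\begin{align*}
u[l,j,j';m,\alpha]&:=\sum_{m'\in[r]}G[ml,m'j]\,E_\alpha[m',j'],\\
v[k,i,i';t,\beta]&:=\sum_{t'\in[s]}H[kt,it']\,F_\beta[i',t'],
\end{align*}
where $k,i,i',m\in[r]$ and $l,j,j',t\in[s]$. Let $\psi=u\otimes v$. We regard $(k,l)$, $(i,j)$ and
$(i',j')$ as the indices of the first, second and third copies of $\R^r\otimes\R^s$. The indices
$(m,\alpha)$ and $(t,\beta)$ are auxiliary. With this convention $\psi$ is split.

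\begin{lemma}\label{lem:third}
$\Tr T^3\le\ip{\psi}{K^{\otimes3}\psi}$.
\end{lemma}

\begin{proof}
Writing out $\Tr T^3=\Tr\big((K_{32}\Lambda)^3\big)$ in coordinates gives
\[
\Tr T^3~=~\sum_{(i_p,j_p,k_p,l_p)_{p=1}^3}U\cdot V\cdot\prod_{p=1}^3K[i_pj_p,k_pl_p],
\]
where
\begin{align*}
U&=\sum_{m_1,m_2,m_3}G[m_1l_1,m_2j_2]\;G[m_2l_2,m_3j_3]\;G[m_3l_3,m_1j_1],\\
V&=\sum_{t_1,t_2,t_3}H[k_1t_1,i_2t_2]\;H[k_2t_2,i_3t_3]\;H[k_3t_3,i_1t_1].
\end{align*}
We reshape the middle factor in each product. By \eqref{eq:signed},
\begin{align*}
G[m_2l_2,m_3j_3]&=G^\tau[m_2j_3,m_3l_2]
 =\sum_\alpha\varepsilon_\alpha E_\alpha[m_2,j_3]\,E_\alpha[m_3,l_2],\\
H[k_2t_2,i_3t_3]&=H^\tau[k_2t_3,i_3t_2]
 =\sum_\beta\eta_\beta F_\beta[i_3,t_2]\,F_\beta[k_2,t_3].
\end{align*}
Summing over $m_2,m_3,t_2,t_3$, and using the symmetry of $G$ and $H$, we get
\begin{align*}
U&=\sum_{m,\alpha}\varepsilon_\alpha\;u[l_1,j_2,j_3;m,\alpha]\;u[j_1,l_3,l_2;m,\alpha],\\
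V&=\sum_{t,\beta}\eta_\beta\;v[k_1,i_2,i_3;t,\beta]\;v[i_1,k_3,k_2;t,\beta].
\end{align*}
Let $\Sigma$ be the diagonal matrix that multiplies each coordinate by $\varepsilon_\alpha\eta_\beta$.
Let $\Pi$ be the permutation matrix that exchanges the second and third copies. Since
$K[i_1j_1,k_1l_1]=K[k_1l_1,i_1j_1]$, the formulas above say that
\[
\Tr T^3~=~\ip{\Sigma\psi}{K^{\otimes3}\,\Pi\psi}.
\]
The matrix $K^{\otimes3}$ is PSD, and $\Sigma$ and $\Pi$ are orthogonal matrices that commute with it.
So the Cauchy--Schwarz inequality gives
\[
\Tr T^3\le\ip{\Sigma\psi}{K^{\otimes3}\Sigma\psi}^{1/2}\ip{\Pi\psi}{K^{\otimes3}\Pi\psi}^{1/2}
=\ip{\psi}{K^{\otimes3}\psi}. \qedhere
\]
\end{proof}

\subsection{Bounding the Cube in terms of $B^*$}

\begin{lemma}\label{lem:pull}
$\ip{\psi}{K^{\otimes3}\psi}\le9\cdot244\,DB^*$.
\end{lemma}

\begin{proof}
Let $\phi=\vc(G)\otimes\vc(H)$, with entries $G[ml,m'j]\,H[kt,it']$. The pairs $(k,l)$, $(i,j)$ and
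$(m',t')$ are three disjoint links. The vector $\psi$ is obtained from $\phi$ by applying to the link
$(m',t')$ the linear map $J$ with entries
\[
J[(i',j',\alpha,\beta),(m',t')]~=~E_\alpha[m',j']\,F_\beta[i',t'].
\]
For an $r\times r$ matrix $P$ and an $s\times s$ matrix $Q$, direct multiplication gives
\begin{equation}\label{eq:J}
J^T(P\otimes Q\otimes I)J~=~\Big(\sum_\alpha E_\alpha QE_\alpha^T\Big)\otimes
\Big(\sum_\beta F_\beta^TPF_\beta\Big).
\end{equation}
In particular $J^TJ=9D\cdot I$, by \eqref{eq:marg}. Define
\[
X^\circ~:=~\frac1{9D}\,J^T(X\otimes I)J .
\]
By \eqref{eq:J}, $X^\circ$ lies in $\Alt_r\otimes\Alt_s$. Also $I+X^\circ=J^T(K\otimes I)J/(9D)$ is
PSD. Hence $I+X^\circ\in\cG$ by Lemma~\ref{lem:basic}.

We can now bound the four terms in Lemma~\ref{lem:decouple}. By \eqref{eq:B},
\[
\|\psi\|^2=9D\,\|G\|_F^2\|H\|_F^2\le9DB^*.
\]
The quantity $\ip{\psi}{X^{(1)}X^{(2)}\psi}$ is $9D$ times the two-link term with $X$ on $(k,l)$ and
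$X$ on $(i,j)$. The quantities $\ip{\psi}{X^{(1)}X^{(3)}\psi}$ and $\ip{\psi}{X^{(2)}X^{(3)}\psi}$ are
$9D$ times the two-link terms with $X^\circ$ on $(m',t')$ and with $X$ on $(k,l)$ and $(i,j)$
respectively. By Lemma~\ref{lem:link}, the total is at most $9D(1+3\cdot81)B^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The eigenvalues of $T$ are non-negative, so $(\Tr T^2)^2\le\Tr T\cdot\Tr T^3$. By
Lemmas~\ref{lem:third} and~\ref{lem:pull}, this gives $(B^*)^2\le D^2\cdot9\cdot244\,DB^*$. Dividing by
$B^*$ proves the theorem.
\end{proof}

\section{Lower Bounding $B^*$ in terms of the Spectrum}\label{sec:lower}

\subsection{A Test Vector for the Cube}

\begin{theorem}\label{thm:lower}
Let $\Gamma\in\cG$ and $\rho:=\Tr\big(\Gamma(2I-\Gamma)^2\big)$. Then
\[
\rho\,\big(\rho-2D^{3/2}\big)~\le~D^2\sqrt{244\,B^*}.
\]
\end{theorem}

Fix a factorization $(A_a)$ of $\Gamma$. In this section $\psi$ denotes the vector
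$\vc(\Gamma)\otimes\vc(\Gamma)$, with its legs labelled as follows:
\[
\psi[i_1j_1,\,i_2j_2,\,i_3j_3;\,m,t]~:=~\Gamma[mj_1,i_2j_3]\cdot\Gamma[i_1j_2,i_3t].
\]
Here $(i_p,j_p)$ indexes the $p$-th copy, and $m\in[r]$ and $t\in[s]$ are auxiliary. The first factor
holds $j_1,i_2,j_3$ and the second holds $i_1,j_2,i_3$. So $\psi$ is split, and the three copies are
disjoint links. Define two vectors $w$ and $w'$ by
\begin{align*}
w[a,b,c,m,t]&:=\sum_{(i_p,j_p)_{p=1}^3}A_a[i_1,j_1]\,A_b[i_2,j_2]\,A_c[i_3,j_3]\;
\psi[i_1j_1,i_2j_2,i_3j_3;m,t],\\
w'[a,b,c,m,t]&:=(A_aA_b^TA_c)[m,t]~=~\sum_{k,l}A_a[m,l]\,A_b[k,l]\,A_c[k,t].
\end{align*}

\begin{lemma}\label{lem:norms}
$\|w\|^2\le244\,B^*$ and $\|w'\|^2=D^2$.
\end{lemma}

\begin{proof}
We have $\|w\|^2=\ip{\psi}{\Gamma^{\otimes3}\psi}$. By Lemma~\ref{lem:decouple}, this is
$\|\Gamma\|_F^4$ plus three two-link terms. By \eqref{eq:B} and Lemma~\ref{lem:link}, it is at most
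$(1+3\cdot81)B^*$.

For the second claim, we sum over $c$, then $b$, then $a$, using Lemma~\ref{lem:basic}(b):
\[
\|w'\|^2=\sum_{a,b,c}\Tr\big(A_aA_b^TA_cA_c^TA_bA_a^T\big)=s\cdot r\cdot\Tr(sI_r)=D^2. \qedhere
\]
\end{proof}

Let $R:=\Gamma\,\Gamma^\tau=\Gamma^\tau\,\Gamma=\Gamma(2I-\Gamma)$ and $S:=R^\tau$. Both matrices are
symmetric.

\begin{lemma}\label{lem:pairing}
$\ip{w}{w'}=2\Tr S^2-\Tr(\Gamma S^2)$.
\end{lemma}

\begin{proof}
Summing over $a,b,c$ gives
\[
\ip{w}{w'}=\sum\Gamma[i_1j_1,ml]\;\Gamma[mj_1,i_2j_3]\cdot
\Gamma[i_1j_2,i_3t]\;\Gamma[i_3j_3,kt]\cdot\Gamma[i_2j_2,kl],
\]
where the sum is over all the displayed indices. The indices $m,j_1$ occur only in the first two
factors, and $i_3,t$ occur only in the next two. Since
$\Gamma[i_1j_1,ml]=\Gamma^\tau[i_1l,mj_1]$ and $\Gamma[i_3j_3,kt]=\Gamma^\tau[i_3t,kj_3]$, we have
\begin{align*}
\sum_{m,j_1}\Gamma[i_1j_1,ml]\;\Gamma[mj_1,i_2j_3]&=R[i_1l,i_2j_3]=S[i_1j_3,i_2l],\\
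\sum_{i_3,t}\Gamma[i_1j_2,i_3t]\;\Gamma[i_3j_3,kt]&=R[i_1j_2,kj_3]=S[i_1j_3,kj_2].
\end{align*}
Summing the product of these two expressions over $i_1,j_3$ gives $S^2[i_2l,kj_2]$. The last factor is
$\Gamma[i_2j_2,kl]=\Gamma^\tau[i_2l,kj_2]$. Therefore
$\ip{w}{w'}=\ip{S^2}{\Gamma^\tau}=\ip{S^2}{2I-\Gamma}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The partial transpose preserves the Frobenius norm. So Lemma~\ref{lem:basic}(c) gives
\[
\Tr S^2=\Tr R^2=\Tr\big(\Gamma^2(2I-\Gamma)^2\big)\le\sqrt D\,\rho .
\]
Also $\Tr(\Gamma S)=\ip{\Gamma^\tau}{R}=\rho$. Applying the Cauchy--Schwarz inequality to
$\Gamma^{1/2}$ and $S\Gamma^{1/2}$, we get
\[
\Tr(\Gamma S^2)~\ge~\frac{\big(\Tr(\Gamma S)\big)^2}{\Tr\Gamma}~=~\frac{\rho^2}{D}.
\]
Lemmas~\ref{lem:pairing} and~\ref{lem:norms} now give
\[
\frac{\rho^2}{D}-2\sqrt D\,\rho~\le~-\ip{w}{w'}~\le~\|w\|\,\|w'\|~\le~D\sqrt{244\,B^*}.
\]
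Multiplying by $D$ proves the theorem.
\end{proof}

\subsection{$\Omega(n^{5/4})$ Lower Bound for Real Formulas}

\begin{proof}[Proof of Theorem~\ref{thm:frob}]
Let $\Gamma\in\cG$. Theorems~\ref{thm:upper} and~\ref{thm:lower} together give
\[
\rho\,\big(\rho-2D^{3/2}\big)~\le~732\,D^{7/2}.
\]
If $\rho>29D^{7/4}$, the left side would exceed $29\cdot27\,D^{7/2}=783\,D^{7/2}$. Hence
$\rho\le29D^{7/4}$. By the Cauchy--Schwarz inequality for the eigenvalues of $\Gamma$,
\[
\|\Gamma\|_F^2-2D~=~\Tr\big(\Gamma(\Gamma-2I)\big)~\le~\sqrt{\Tr\Gamma\cdot\rho}
~\le~\sqrt{29}\,D^{11/8}.
\]
Since $D\ge1$ and $2+\sqrt{29}<8$, we conclude that $\|\Gamma\|_F^2\le8D^{11/8}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A real formula of size $[r,s,N]$ gives a matrix $\Gamma\in\cG$ of rank at most $N$. Then
\[
D^2=(\Tr\Gamma)^2\le N\,\|\Gamma\|_F^2\le8N\,D^{11/8},
\]
and so $N\ge D^{5/8}/8$.
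\end{proof}

\section{$\Omega(n^{3/2})$ Lower Bound for Lagrange's Identity}\label{sec:lagrange}

Here $r=s=n$, so an $x$-leg can also be exchanged with a $y$-leg. A single reshaping of this kind
replaces the decoupling argument.

\begin{proof}[Proof of Theorem~\ref{thm:lagrange}]
Suppose that $\|x\|^2\|y\|^2-\langle x,y\rangle^2=\sum_{a=1}^N(x^TA_ay)^2$. Setting $y=x$ shows that
every $A_a$ is antisymmetric. Let $\Gamma=\sum_a\vc(A_a)\vc(A_a)^T$ and $\omega=\vc(I_n)$, and let $W$
be the matrix that exchanges the two factors of $\R^n\otimes\R^n$. Then $\Gamma W=-\Gamma$ and
$(\omega\omega^T)^\tau=W$. Since $\Gamma+\omega\omega^T\in\cG$, we have
\[
\Tr\Gamma=n(n-1),\qquad\Gamma^\tau=2I-\omega\omega^T-W-\Gamma .
\]

Let $\Phi=\sum_aA_a\otimes A_a$. By the antisymmetry of the $A_a$,
\[
(\Gamma^\tau W)[ij,kl]=\Gamma[ik,lj]=\sum_aA_a[i,k]\,A_a[l,j]=-\Phi[ij,kl].
\]
Hence $\Phi=I-2W+\omega\omega^T-\Gamma$. On symmetric tensors $\Phi$ equals $\omega\omega^T-I$, which has
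one eigenvalue $n-1$ and all other eigenvalues $-1$. On antisymmetric tensors $\Phi$ equals $3I-\Gamma$.
On the other hand,
\[
\Tr\Phi^3~=~\sum_{a,b,c}\big(\Tr(A_aA_bA_c)\big)^2~\ge~0 .
\]

Let $\lambda_1,\lambda_2,\dots$ be the nonzero eigenvalues of $\Gamma$, of which there are at most $N$,
and write $t_+=\max(t,0)$. Each of the $\binom n2$ eigenvalues of $\Phi$ on antisymmetric tensors is at
most $3$. So $\Tr\Phi^3\ge0$ implies
\[
\sum_m(\lambda_m-3)_+^3~\le~(n-1)^3+27\binom n2~\le~n^3+14n^2 .
\]
By H\"older's inequality,
\[
n(n-1)-3N~\le~\sum_m(\lambda_m-3)_+~\le~N^{2/3}\,(n^3+14n^2)^{1/3}.
\]
If $N\le n^{3/2}$, the left side is $(1-o(1))n^2$, and therefore $N\ge(1-o(1))n^{3/2}$.
\end{proof}

\section{Open Problems}

Theorem~\ref{thm:main} rules out real formulas of linear size, but it does not determine the growth of
$S_{\R}(n)$.

\begin{enumerate}
\item The known bounds on $S_{\R}(n)$ are now $\Omega(n^{5/4})$ and $O(n^2/\log n)$. Are there real
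formulas with $O(n^{2-\varepsilon})$ squares, as there are over $\mathbb{C}$?

\item How large can $\|\Gamma\|_F^2$ be for $\Gamma\in\cG$ when $r=s=n$? The Hurwitz--Radon formulas give
$\Omega(n^2\log n)$, and Theorem~\ref{thm:frob} gives $O(n^{11/4})$. A bound of $n^{2+o(1)}$ would show
that $S_{\R}(n)=n^{2-o(1)}$.

\item Is $S_{\mathbb{C}}(n)=\Omega(n^{1+\varepsilon})$ for some $\varepsilon>0$? The cancellation in
Lemma~\ref{lem:decouple} is algebraic, but each of our later estimates uses positivity.
\end{enumerate}

\end{document}
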